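\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\wt}{wt}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
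\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bW}{\mathbb W}
\newcommand{\Gm}{\mathbb G_m}

\title{Band and Pfaffian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be an integral projective curve of arithmetic genus $g\ge2$ with
planar singularities. Rank-$2$ vector bundles on $C$ with a fixed determinant
are compactified by Pfaffian sheaves. For a determinant of any degree, we
construct a full semiorthogonal decomposition of the associated moduli category
whose blocks are derived categories of Hilbert schemes of points of $C$. The
statement and the proof do not depend on the parity of the degree. For smooth
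curves they recover both Tevelev's theorem and the Sink--Tevelev decomposition
of the noncommutative resolution in even degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be an integral projective curve of arithmetic genus $g\ge2$ with
planar singularities, and let $\Lambda$ be a line bundle on $C$ of arbitrary
degree $d$. Write $F^D=\sHom(F,\Lambda)$. A \emph{Pfaffian sheaf} is a
torsion-free sheaf $E$ of rank $2$ with a skew-symmetric form
$\varphi:E\otimes E\to\Lambda$ that induces an isomorphism $E\simeq E^D$. If
$E$ is locally free, then $\varphi$ is an isomorphism $\det E\simeq\Lambda$.
Let $\cN$ be the stack of Pfaffian sheaves with $E$ semistable. It is an
integral local complete intersection of dimension $3g-3$, in which vector
bundles are dense (Corollary~\ref{flat}).

Let $\cE$ be the universal sheaf and $\pi:C\times\cN\to\cN$ the projection.
For a line bundle $V$ on $C$, put
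\[
 \cE_V=R\pi_*(\cE\otimes V),\qquad \Theta=(\det\cE_{\cO})^{-1}.
\]
Let $\cT_k\subset\Perf(\cN)$ be the thick subcategory generated by the
products $\cE_{V_1}\otimes\cdots\otimes\cE_{V_n}$ with $0\le n\le k$.

A strictly polystable point of $\cN$ has the form $F\oplus F^D$ with
$2\deg F=d$, and $\Gm$ acts on it with weights $(-1,1)$. Let
$\bW\subset\Perf(\cN)$ consist of the complexes whose derived fibers at all
these points have weights in $[1-g,g-1]$. If $d$ is odd, then
$\bW=\Perf(\cN)$.

\begin{theorem}\label{Main}
The category $\bW$ has a semiorthogonal decomposition into four mega-blocks,
\begin{equation}\label{four}
 \bW=\bigl\langle\,\Theta^{-3}\otimes\cT_{g-2},\quad
 \Theta^{-2}\otimes\cT_{g-2},\quad
 \Theta^{-1}\otimes\cT_{g-1},\quad \cT_{g-1}\,\bigr\rangle .
\end{equation}
For $k\le g-1$ we have $\cT_k=\langle\cA_0,\ldots,\cA_k\rangle$, where $\cA_l$
is admissible and equivalent to the category $\Perf(C^{[l]})$ of perfect
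complexes on the Hilbert scheme of $l$ points of $C$.
\end{theorem}

The automorphism $-1$ of $E$ splits $\bW$ into an orthogonal sum
$\bW^+\oplus\bW^-$, and it acts on $\Theta^j\otimes\cA_k$ by $(-1)^{jd+k}$.

\begin{corollary}\label{parity}
\textup{(a)} Let $d$ be even. Then $\bW^\pm$ has a semiorthogonal
decomposition into blocks $\Perf(C^{[k]})$ with $(-1)^k=\pm1$. Such a block
occurs four times if $k\le g-2$ and twice if $k=g-1$.

\textup{(b)} Let $d$ be odd, and let $N$ be the closure of the locus of vector
bundles with determinant $\Lambda$ in the moduli space of stable torsion-free
sheaves of rank $2$. Then $D^b(N)$ has a semiorthogonal decomposition in which
$D^b(C^{[k]})$ occurs twice for $k\le g-2$ and once for $k=g-1$. The same holds
with $\Perf$ in place of $D^b$.
\end{corollary}

For smooth $C$, part (b) is the main theorem of Tevelev \cite{Te}. It was
conjectured by Narasimhan and by Belmans--Galkin--Mukhopadhyay, and
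semiorthogonality was proved in \cite{TT} and \cite{XY}; see these papers for
the history. For smooth $C$ and even $d$, the category $\bW^+$ is the
noncommutative resolution of \cite{SV,Pa}, and its decomposition is due to Sink
and Tevelev \cite{ST}. Later work on smooth curves treats varying determinant
\cite{Kr} and gives partial decompositions in higher rank \cite{Xu}.

The moduli spaces on nodal curves were studied in \cite{Fa,Su,Bh}. Our
hypothesis on $C$ is the one under which Macdonald's formula extends to Hilbert
schemes \cite{MY,MS}. The blocks in Theorem~\ref{Main} cannot be decomposed
further, by a theorem of Jiang and Lin \cite{JL}. Singular curves tend to come
with a determinant of even degree. This is so for the spectral curves of
$SU^*(2n)$-Higgs bundles, whose spectral data have rank $2$ \cite{HS}.

As in \cite{Te}, we work on a space of pairs $(E,s)$ in the sense of Thaddeus
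\cite{Th}, generate its derived category by three families of objects, and push
them forward to obtain four mega-blocks. The mutations of \cite{Te} use tensor
bundles on $\Sym^kC$ and smooth incidence varieties, which are not available
when $C$ is singular. We replace them by a calculation with weights. The stack
of pairs has two stratifications whose centers are Hilbert schemes
(Section~\ref{StrataSection}). A \emph{band} is a category of tautological
complexes whose weights at all the centers lie in one interval. The main step,
Theorem~\ref{BasicBand}, finds the derived category of $C^{[k]}$ in a band of
width $2k$. Semiorthogonality and fullness then become comparisons of
intervals. We do not use the theorems of \cite{Te,TT,ST}.

The argument is limited to rank $2$. It does not cover reducible or nonplanar
curves, and it does not give closed formulas for the Fourier--Mukai kernels.

\subsection*{Notation and conventions}
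We work over $\mathbb C$. Functors between derived categories are derived, and
these categories carry their standard enhancements. For a smooth stack
$\mathcal Y$ we write $D(\mathcal Y)=\Perf(\mathcal Y)$. Subcategories are
generated as thick subcategories. In $\langle\cA,\cA'\rangle$ there are no
morphisms from $\cA'$ to $\cA$. We put $\cT_k=0$ for $k<0$.

Tensoring $E$ by a line bundle preserves $\cT_k$, $\Theta$ and $\bW$. So we
may assume that
\[
 d=2g-2+\epsilon,\qquad \epsilon=\chi(E)\in\{1,2\}.
\]
We put
\[
 u_l=d-2l,\qquad a_l=u_l+g-1 .
\]
Note that $l<d/2$ if and only if $l\le g-1$.

\section{Two Stratifications}\label{StrataSection}

We first prove Theorem~\ref{Main} for a versal family, where the total spaces
are smooth. The goal of this section is Proposition~\ref{strata}.

\begin{notation}\label{family}
Deformations of locally planar curves and of line bundles on them are
unobstructed. So $(C,\Lambda)$ is a fiber of a family $(\cC,\Lambda)$ of
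integral locally planar curves with line bundles over a smooth connected affine
variety $B$, with smooth classifying morphism. Its general fiber is smooth.

After shrinking $B$, we may assume that $\cC$ is a divisor in a smooth
quasi-projective family of surfaces $Y\to B$. Indeed, embed $\cC$ in
$\mathbb P^n_B$. The intersection of $n-2$ general hypersurfaces of large
degree containing $C$ is smooth along $C$ \cite{AK}, and these hypersurfaces
extend to hypersurfaces containing $\cC$.

Until Section~\ref{FiberSection}, the symbols $\cN$, $\cT_k$, $\bW$ refer to
this family, and $V$ denotes a line bundle on $\cC$. Since $B$ is affine, thick
subcategories are $B$-linear. Let $H_k$ be the relative Hilbert scheme of $k$
points of $\cC/B$. It is flat and projective over $B$, with integral fibers of
dimension $k$ \cite{AIK}. Let $H_{k-1,k}$ be the scheme of nested subschemes
$Z'\subset Z$ of lengths $k-1$ and $k$.
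\end{notation}

Our curves are Gorenstein. Hence duality is exact and involutive on flat
families of torsion-free sheaves, and it commutes with base change. In
particular, $Z\mapsto I_Z^\vee$ identifies $H_k$ with the moduli space of
torsion-free sheaves of rank $1$ and degree $k$ with a nonzero section
\cite[Appendix~B]{PT}.

\begin{notation}
A \emph{pair} is a Pfaffian sheaf with a line in $H^0(E)$, which we write as
$s:\cO(-1)\to E$. Its zero scheme $Z(s)$ is defined by
\[
 \Coker\bigl(\varphi(s,-):E\to\Lambda(1)\bigr)=\Lambda(1)|_{Z(s)}.
\]
The saturation of $s$ is $I_{Z(s)}^\vee$, whose degree is the length of $Z(s)$.
Let $\cP_{\le l}$ be the stack of pairs for which this length is at most $l$,
and let $\cP=\cP_{\le d/2}$. It is of finite type and has affine diagonal. Let
$\cM\subset\cP$ be the open substack where $E$ is semistable. The forgetful
morphism $\zeta:\cM\to\cN$ has fibers $\mathbb PH^0(E)$. We use the notation
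$\cE_V$ and $\Theta$ on $\cP$ as well.
\end{notation}

The next proof combines the method of \cite{FGS} with the standard construction
of Pfaffian presentations; see \cite{Be}.

\begin{lemma}\label{smooth}
$\cN$, $\cP$, $H_k$ and $H_{k-1,k}$ are smooth over $\mathbb C$.
\end{lemma}

\begin{proof}
By the choice of $B$, it suffices to lift a collection
$(C,\Lambda,E,\varphi)$, with or without $s$, along a small extension $A'\to A$
of Artinian algebras. Choose an affine open subset $C^\circ$ of the smooth
locus on which $\Lambda$ is trivial and $E$ has a symplectic basis, with first
vector $s$ if $s$ is given. The data on $C^\circ$ lift trivially.

Suppose that they also lift on a small affine neighborhood $C_x$ of each point
$x\notin C^\circ$. The trivialization over the smooth affine curve
$C_x\setminus x$ then lifts. All overlaps lie in $C^\circ$, so these
trivializations glue the local lifts. Thus the problem is local.

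Write $\cO_{C,x}=Q/(f)$, where $Q$ is a local ring of a smooth surface over
$A$, and trivialize $\Lambda$. Take a minimal resolution
$0\to P_1\xrightarrow{M}P_0\to E\to0$ over $Q$. Then $E^\vee=\Coker M^t$, and
the pairing with $E$ is given by $fM^{-1}$. Lift $\varphi$ to maps
$v:P_0\to P_1^*$ and $w:P_1\to P_0^*$ with $vM=M^tw$. Since $\varphi$ is skew,
$(-w^t,-v^t)$ is another lift. After averaging, $w=-v^t$. By minimality $v$ is
invertible, and $vM$ is skew. So we may assume that $M$ is skew and
$\varphi=\pm fM^{-1}$.

Away from $x$, the module $E$ is locally free of rank $2$ over $Q/(f)$. There
$M$ is locally the sum of an invertible skew matrix and a skew $2\times2$
matrix whose entries generate $(f)$. Hence $\Pf(M)/f$ is a unit on the
punctured spectrum of $Q$, and therefore in $Q$, which has depth $2$. Lift $M$
to a skew matrix $M'$ over $A'$. The curve $\Pf(M')=0$, the module $\Coker M'$
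and a unit multiple of $\Pf(M')M'^{-1}$ give the required lift. The section $s$
lifts as well.

For Hilbert schemes the problem is local for the same reason. A subscheme $Z$,
or a flag $Z'\subset Z$, lifts in the surface because the corresponding Hilbert
schemes of a surface are smooth \cite{Ch,ES}. We then lift $f\in I_Z$.
\end{proof}

For $0\le l\le d/2$, define $\iota_l:H_l\times B\Gm\to\cP$ by
$Z\mapsto F\oplus F^D$, where $F=I_Z^\vee$ contains $s$ and $\Gm$ acts with
weights $(-1,1)$. Write $\wt_l(A)$ for the set of weights of $\iota_l^*A$.
Since $\chi(F^D)-\chi(F)=u_l$, we have
\begin{equation}\label{weights}
 \wt_l\cO(1)=\{1\},\qquad \wt_l\cE_V\subset\{-1,1\},\qquad
 \wt_l\Theta^{-1}=\{u_l\}.
\end{equation}

Recall that a \emph{$\Theta$-stratum} of a smooth stack $\mathcal Y$ is a union
of components of the stack of maps $[\mathbb A^1/\Gm]\to\mathcal Y$ on which
evaluation at $1$ is a closed immersion \cite{HL2}. (The name is unrelated to
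our line bundle.) Evaluation at $0$ is a smooth morphism from the stratum to
its \emph{center}. Along the center, the tangent complex of $\mathcal Y$ splits
by the sign of the weights into the normal bundle, the tangent complex of the
center, and the relative tangent complex of this morphism.

\begin{proposition}\label{strata}
\textup{(a)} For $0\le l\le d/2$, the locus
$S_l=\cP_{\le l}\setminus\cP_{\le l-1}$ is a $\Theta$-stratum of $\cP_{\le l}$
of codimension $l$, with center $\iota_l$. Along the center, its normal bundle
and its relative cotangent complex have weight $2$.

\textup{(b)} We have $\cP\setminus\cM=U_0\sqcup\cdots\sqcup U_{g-1}$, where
$U_l$ is a $\Theta$-stratum of $\cP\setminus\bigcup_{m<l}U_m$ of codimension
$a_l$, with center $\iota_l$. Along the center, its normal bundle and its
relative cotangent complex have weight $-2$.
\end{proposition}

\begin{proof}
A map $B\Gm\to\cP$ is a grading of $E$ for which $\varphi$ has degree $0$ and
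$s$ is homogeneous. The components on which $s$ has weight $-1$ are the
$\iota_l$. By the Rees construction, the maps $[\mathbb A^1/\Gm]\to\cP$ over
$\iota_l$, for the two orientations of $\Gm$, are exact sequences of flat
families
\[
 0\to F\to E\to F^D\to0\qquad\text{or}\qquad 0\to F^D\to E\to F\to0 .
\]
In the first case $s$ lies in $F$, and in the second its image in $F$ is
nonzero on every fiber. Compatibility with $\varphi$ is automatic, since it can
be checked on the smooth locus of the curve.

A sequence of the first kind exists exactly when $Z(s)$ is flat of degree $l$,
and then it is unique. So these sequences form the flattening stratum $S_l$ of
the universal zero scheme, which is closed in $\cP_{\le l}$.

If $E$ is unstable, its maximal destabilizing subsheaf has degree greater than
$d/2$ and cannot contain $s$. This gives a sequence of the second kind with
$0\le l<d/2$. On the open substack where $E$ has no rank-$1$ quotient of degree
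less than $l$, every rank-$1$ quotient of degree $l$ is torsion-free. For two
such quotients $F$ and $F'$, we have $\Hom(F^D,F')=0$ by degree. So the
relative Quot scheme is proper, injective on geometric points and unramified
over this substack. It is the closed substack $U_l$.

The Lie algebra of automorphisms at a point of $\iota_l$ has weights in
$\{0,-2\}$, and only weight $0$ if $l<d/2$. So all other weight components of
the tangent complex are vector bundles on $H_l$. Since $H_l$ is connected, we
may compute ranks on a smooth curve. There the relative tangent complex of
$\cP/B$ is the cone of
$\mathbb C\oplus R\Gamma(\mathfrak{sl}\,E)\to R\Gamma(E)(1)$. Its components of
nonzero weight are $R\Gamma(\Lambda^{-1}(2Z))[1]$, of weight $-2$ and rank
$a_l$, and $H^0(\Lambda(-Z)|_Z)$, of weight $2$ and rank $l$. The first is
tangent to $S_l$ and the second to $U_l$.
\end{proof}

\begin{corollary}\label{flat}
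The stacks $\cN$ and $\cP$ are irreducible, of relative dimensions $3g-3$ and
$3g-4+\epsilon$ over $B$. The stack $\cN$ is flat over $B$. Its fibers are
integral local complete intersections in which vector bundles are dense.
\end{corollary}

\begin{proof}
The fibers of $S_l\to B$ have dimension $l+a_l-1=3g-4+\epsilon-l$. The open
stratum $S_0$ parametrizes extensions of $\Lambda$ by $\cO$, so it and its
fibers are irreducible. It is dense by Proposition~\ref{strata}(a).

The morphism $\zeta$ is surjective, with fibers of dimension at least
$\epsilon-1$. So $\cN$ is irreducible and its fibers over $B$ have dimension at
most $3g-3$, with equality for smooth curves. Since $\cN$ and $B$ are smooth,
$\cN\to B$ is flat with local complete intersection fibers. By dimension, the
image of $S_0$ is dense in each fiber. It consists of vector bundles, which are
smooth points of the fiber. Hence the fibers are integral.
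\end{proof}

Relative duality gives
$\cE_V^\vee\simeq\cE_{V^{-1}\Lambda^{-1}\omega_{\cC/B}}[1]$. Thus
$\cT_k^\vee=\cT_k$, and clearly $\cT_k\otimes\cT_l\subset\cT_{k+l}$. The
following calculation is adapted from \cite[Section~7]{Te}.

\begin{lemma}\label{push}
We have $\zeta_*\cO\simeq\cO$ and
$\zeta_*\Theta(-\epsilon)\simeq\cO[1-\epsilon]$. Furthermore,
\[
 \zeta_*\cO(t)\in\cT_t\quad(t\ge0),\qquad
 \zeta_*\cO(t)\in\Theta^{-1}\otimes\cT_{-t-\epsilon}\quad(t<0).
\]
\end{lemma}

\begin{proof}
Represent $\cE_\cO$ by a complex of vector bundles $[P^0\to P^1]$ of ranks $n$
and $n-\epsilon$. Then $\cM$ is the zero locus of a section of $P^1(1)$ on the
bundle of lines in $P^0$. This section is regular by Corollary~\ref{flat}. For
$t>-\epsilon$, the terms of its Koszul complex twisted by $\cO(t)$ have no
higher direct images. So $\zeta_*\cO(t)$ is $\Sym^t(\cE_\cO^\vee)$ for $t\ge0$
and vanishes for $-\epsilon<t<0$. The other values of $t$ follow by duality,
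since $\zeta^!\cO=\Theta(-\epsilon)[\epsilon-1]$.
\end{proof}

\section{Bands}\label{BandSection}

In this section we find the blocks inside $D(\cP)$. The proof of the main
statement, Theorem~\ref{BasicBand}, is postponed to
Section~\ref{AnalysisSection}.

Let $j_l:S_l\to\cP_{\le l}$ and $\varpi_l:S_l\to H_l$ be the natural maps. For
$G\in D(H_l)$, put
\[
 \Upsilon_l(G)=(j_{l*}\varpi_l^*G)(l)\in D(\cP_{\le l}).
\]
Since the conormal bundle has rank $l$ and weight $-2$, we have
$\wt_l\Upsilon_l(G)\subset[-l,l]$, and the component of weight $l$ is $G$.

We use the following results on strata in smooth stacks; see
\cite[Section~1]{TW}, \cite[Sections~2 and~3]{HL1} and, for stacks without a
given quotient presentation, \cite{HL2}. We state them in our situation.

\begin{theorem}\label{windows}
Let $S\subset\mathcal Y$ be one of the strata $S_l$ or $U_l$, in the ambient
stack given in Proposition~\ref{strata}. Let $c$ be its codimension. Let
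$\mathbf N$ and $\mathbf L$ be its normal bundle and its relative cotangent
complex, restricted to the center.
\begin{enumerate}
\item[(a)] For $A\in D(\mathcal Y)$, the local cohomology
$R\Gamma_S(\mathcal Y,A)$ has a finite filtration whose quotients are the
weight-zero parts of
\[
 R\Gamma\bigl(H_l,\ \iota_l^*A\otimes\det\mathbf N\otimes\Sym^m\mathbf N
 \otimes\Sym^n\mathbf L\bigr)[-c],\qquad m,n\ge0.
\]
\item[(b)] For any set $I$ of $2c$ consecutive integers, restriction is an
equivalence $\{A\in D(\mathcal Y):\wt_lA\subset I\}\to D(\mathcal Y\setminus S)$.
\item[(c)] The functor $\Upsilon_l$ is fully faithful. If $A\in D(S_l)$ has
weights at most $w$, there is a morphism $A\to(\varpi_l^*G)(w)$ that induces an
isomorphism in weight $w$ on the center. It is an isomorphism if $w$ is the
only weight of $A$.
\end{enumerate}
\end{theorem}

Applying part (a) to one stratum at a time gives the next statement.

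\begin{corollary}\label{vanishing}
Let $A\in D(\cP)$. Then $R\Gamma(\cM,A)$ is a perfect complex on $B$, and
\begin{align*}
 R\Gamma(\cP,A)&\simeq R\Gamma(\cP_{\le k},A)
   &&\text{if }\ \wt_lA>-2l\ \text{ for }k<l\le d/2,\\
 R\Gamma(\cP,A)&\simeq R\Gamma(\cM,A)
   &&\text{if }\ \wt_lA<2a_l\ \text{ for }0\le l<d/2.
\end{align*}
Here $k=-1$ is allowed, with $\cP_{\le-1}=\varnothing$.
\end{corollary}

\begin{definition}
The \emph{band} $\cB[\alpha,\beta]\subset D(\cP)$ is generated by the complexes
\[
 \cE_{V_1}\otimes\cdots\otimes\cE_{V_n}(t),\qquad
 [t-n,t+n]\subset[\alpha,\beta].
\]
\end{definition}

By \eqref{weights}, its objects have weights in $[\alpha,\beta]$ at every
center. So Corollary~\ref{vanishing} shows that, for $0\le k\le g-1$, both
restriction functors
\begin{equation}\label{ff}
 \cB[-k,k]\to D(\cP_{\le k}),\qquad \cB[-k,k]\to D(\cM)
\end{equation}
are fully faithful. For the second one we use $a_l\ge g$.

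\begin{theorem}\label{BasicBand}
For $0\le k\le g-1$ and $G\in D(H_k)$, the complex $\Upsilon_k(G)$ is the
restriction of an object of $\cB[-k,k]$.
\end{theorem}

These objects form a subcategory $\cD_k\subset\cB[-k,k]$, which is $B$-linearly
equivalent to $D(H_k)$. They vanish on $\cP_{\le k-1}$. They play the role of
the blocks given by incidence varieties in \cite{Te}.

\begin{lemma}\label{generation}
Choose intervals $I_l\subset\mathbb Z$ for $0\le l\le d/2$, and let
$\cW\subset D(\cP)$ be defined by the conditions $\wt_lA\subset I_l$. Let
$\cG\subset\cW$ be a thick subcategory. Suppose that, whenever
$[t-l,t+l]\subset I_l$ and $G\in D(H_l)$, some object of $\cG$ restricts to
$\Upsilon_l(G)(t)$. Then $\cG=\cW$.
\end{lemma}

\begin{proof}
Define $\cW_l\subset D(\cP_{\le l})$ by the conditions at $H_0,\ldots,H_l$, and
let $\cG_l\subset\cW_l$ be generated by the restrictions of objects of $\cG$.
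We prove that $\cG_l=\cW_l$ by induction, starting from $l=-1$.

Let $\alpha=\min I_l$, and let $\cW_l'\subset\cW_l$ be defined by
$\wt_lA<\alpha+2l$. Suppose that $A\in\cW_l$ has top weight $w\ge\alpha+2l$ at
$H_l$. Theorem~\ref{windows}(c) gives a morphism
$A\to j_{l*}j_l^*A\to\Upsilon_l(G)(w-l)$. Its target lies in $\cG_l$, and its
cone has weights in $[\alpha,w-1]$ at $H_l$. Repeating this, we find a morphism
$A'\to A$ with $A'\in\cW_l'$, whose cone lies in $\cG_l$ and is supported on
$S_l$.

By Theorem~\ref{windows}(b), restriction $\cW'_l\to\cW_{l-1}$ is fully
faithful. The image of $\cG_l\cap\cW_l'$ is thick, and by the previous
paragraph it contains the restrictions of all objects of $\cG$. By induction
this image is $\cW_{l-1}$. Hence $\cW_l'\subset\cG_l$, and so $\cW_l=\cG_l$.
\end{proof}

\begin{corollary}\label{bandSOD}
If $\beta-\alpha<2g$, then $\cB[\alpha,\beta]$ is generated by the categories
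$\cD_l(t)$ with $[t-l,t+l]\subset[\alpha,\beta]$. For $0\le k\le g-1$,
\begin{equation}\label{firstSOD}
 \cB[-k,k]=\bigl\langle\cD_0(k),\ \cD_1(k-1),\ \ldots,\ \cD_k,\
 \cB[-k,k-1]\bigr\rangle .
\end{equation}
\end{corollary}

\begin{proof}
The first assertion is Lemma~\ref{generation} with $I_l=[\alpha,\beta]$. It
shows that the right side of \eqref{firstSOD} generates the left side. Let
$A\in\cD_l(k-l)$, and let $A'$ belong to a later component. If
$A'\in\cD_m(k-m)$ with $m>l$, then $A'^\vee\otimes A$ vanishes on $\cP_{\le l}$
and has weights at least $-2l$. If $A'\in\cB[-k,k-1]$, it vanishes on
$\cP_{\le l-1}$ and has weights at least $1-2l$. In both cases $\RHom(A',A)=0$
by Corollary~\ref{vanishing}.
\end{proof}

\section{Analysis of the basic band}\label{AnalysisSection}

We prove Theorem~\ref{BasicBand} by induction on $k$, adding one point at a
time. For $k=0$ we have $H_0=B$, and the pullback of $G$ to $\cP$ is the
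required object. From now on $1\le k\le g-1$.

\begin{notation}
Let $p$, $q$, $r$ be the maps from $H_{k-1,k}$ to $H_{k-1}$, $H_k$, $\cC$ that
send $Z'\subset Z$ to $Z'$, $Z$ and the support of $I_{Z'}/I_Z$. Let $V^{[k]}$
be the vector bundle on $H_k$ with fibers $H^0(V|_Z)$. The kernel of
$q^*V^{[k]}\to p^*V^{[k-1]}$ is $\cL\otimes r^*V$, where
\begin{equation}\label{L}
 \cL=q^*\det\cO^{[k]}\otimes p^*(\det\cO^{[k-1]})^{-1}.
\end{equation}
\end{notation}

The fibers of $(p,r)$ are projective spaces, so $H_{k-1,k}$ is connected. By
Lemma~\ref{smooth} it is irreducible. Looking at smooth curves, we see that its
dimension is $\dim B+k$.

\begin{lemma}\label{hecke}
The complexes $q_*(p^*G\otimes r^*V\otimes\cL)$, with $G\in D(H_{k-1})$,
generate $D(H_k)$.
\end{lemma}

For a surface, this can be deduced from the derived McKay correspondence of
Bridgeland--King--Reid and Haiman. We give a direct argument.

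\begin{proof}
Consider the relative Hilbert schemes of the family of surfaces $Y/B$ and the
morphisms
\[
 Y^{[k-1]}\times_BY\xleftarrow{\ \tilde p\ }Y^{[k-1,k]}
 \xrightarrow{\ \tilde q\ }Y^{[k]}.
\]
These are projective morphisms of smooth varieties, of degrees $1$ and $k$.
Both are \'etale outside the locus $\partial$ where the new point lies in $Z'$.
This locus is an irreducible divisor, or is empty if $k=1$ \cite{ES}. Both
Jacobians vanish to order one along $\partial$, as one sees from the case
$k=2$. So we may identify $\omega_{\tilde p}$ and $\omega_{\tilde q}$ with
$\cO(\partial)$ in such a way that both Jacobians become its canonical section
$\sigma$.

We claim that $\tilde p_*\tilde q^*$ kills no nonzero quasi-coherent complex.
For any complex $A$ on $Y^{[k-1,k]}$, the unit and counit give a morphism
\[
 A\to\tilde p^!\tilde p_*A\simeq
 \tilde p^*\tilde p_*A\otimes\omega_{\tilde p}\to A\otimes\omega_{\tilde p}.
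\]
This transformation comes from a morphism of kernels
$\cO_\Delta\to\Delta_*\omega_{\tilde p}$, that is, from a section of
$\omega_{\tilde p}$. The section equals $\sigma$ where $\tilde p$ is an
isomorphism, hence everywhere. So if $\tilde p_*\tilde q^*F=0$, then
multiplication by $\sigma$ is zero on $\tilde q^*F$. On the other hand, the
composition
\[
 \cO\to\tilde q_*\cO\xrightarrow{\sigma}\tilde q_*\omega_{\tilde q}\to\cO
\]
is multiplication by $k$, since this holds where $\tilde q$ is \'etale.
Tensoring it with $F$ shows that $F=0$, which proves the claim.

Now let $F$ be a quasi-coherent complex on $H_k$ whose tensor product with each
complex in the statement has no cohomology. Let $F'$ be the direct image of
$F\otimes\det\cO^{[k]}$ on $Y^{[k]}$. The subscheme $H_k\subset Y^{[k]}$ is the
zero locus of a section of a bundle of rank $k$. Both $H_k$ and its preimage
$H_{k-1,k}$ have codimension $k$, so base change applies. Using \eqref{L}, we
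get
\[
 R\Gamma\bigl(\tilde q^*F'\otimes\tilde p^*(G\boxtimes V)\bigr)=0
\]
for all perfect complexes $G$ on $Y^{[k-1]}$ and all line bundles $V$ on $Y$.
Thus $\tilde p_*\tilde q^*F'=0$, and so $F=0$. By \cite[Theorem~2.1]{Ne}, the
duals of our complexes generate $\Perf(H_k)$. Therefore so do the complexes
themselves.
\end{proof}

Let $\cZ\subset\cC\times_B\cP$ be the universal zero scheme. Define
\[
 K(V)=R\pi_*\Bigl(\bigl[\cO(-1)\xrightarrow{s}\cE\to\Lambda(1)\bigr]
 \otimes\Lambda^{-1}V\Bigr)\in\cB[-1,1],
\]
where the Koszul complex is placed in degrees $-2,-1,0$. On each curve, this
complex has cohomology of finite length in degrees $-1$ and $0$, and it is
exact if $Z(s)=\varnothing$. So $K(V)$ is locally a square matrix placed in
degrees $-1,0$. Its cokernel is $\pi_*(V|_\cZ)(1)$, compatibly with base
change. Since the Koszul complex is self-dual, relative duality gives
\begin{equation}\label{Kdual}
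 K(V)\simeq K(V')^\vee[1],\qquad V'=V^{-1}\otimes\Lambda\otimes\omega_{\cC/B}.
\end{equation}

Let $X\subset H_{k-1}\times_B\cP_{\le k}$ be the closed substack defined by
$Z'\subset Z(s)$. Let $p:X\to H_{k-1}$ and $\rho:X\to\cP_{\le k}$ be the
projections, and put
\[
 \Gamma=\rho^{-1}(S_k)=S_k\times_{H_k}H_{k-1,k}.
\]
The morphism $\rho$ identifies $X\setminus\Gamma$ with $S_{k-1}$.

\begin{lemma}\label{incidence}
The stack $X$ is smooth, and $\Gamma$ is a smooth divisor in it. The complex
$\rho^*K(V)$ has a filtration with quotients
\[
 \bigl(p^*V'^{[k-1]}\bigr)^\vee(-1)[1],\qquad
 (\cL\otimes r^*V)|_\Gamma(1),\qquad p^*V^{[k-1]}(1).
\]
\end{lemma}

\begin{proof}
Work on a smooth chart near a point of $S_k$. A minimal model of $K(V)$ is a
$k\times k$ matrix $\nu$, whose entries generate the ideal of the flattening
stratum $S_k$. On $X$, the cokernel of $\nu$ surjects onto the bundle
$p^*V^{[k-1]}(1)$ of rank $k-1$. By \eqref{Kdual}, the cokernel of $\nu^t$ also
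surjects onto a bundle of rank $k-1$. So in suitable bases $\nu|_X$ has only
one nonzero row and only one nonzero column:
\begin{equation}\label{normalform}
 \nu|_X=\operatorname{diag}(h,0,\ldots,0).
\end{equation}
In particular, $\Gamma$ is locally defined in $X$ by the single equation $h=0$.

The stack $\Gamma$ is smooth over $H_{k-1,k}$. Hence it is smooth of dimension
$\dim\cP-k$, and its points over smooth curves are dense. Over smooth curves,
$X$ is cut out in $H_{k-1}\times_B\cP_{\le k}$ by $2k-2$ equations. By
semicontinuity, $X$ has dimension at least $\dim\cP-k+1$ at every point of
$\Gamma$. It follows that $X$ is smooth along $\Gamma$ and that $h$ is not a
zero divisor.

By \eqref{normalform}, the kernel of $\cH^0(\rho^*K(V))\to p^*V^{[k-1]}(1)$ is a
line bundle on $\Gamma$. Restricting to $\Gamma$ identifies it with
$(\cL\otimes r^*V)(1)$. Finally, \eqref{Kdual} gives
$\cH^{-1}(\rho^*K(V))=\sHom(\cH^0(\rho^*K(V')),\cO)$, which is
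$(p^*V'^{[k-1]})^\vee(-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{BasicBand}]
For $G\in D(H_{k-1})$, put $\Phi(G)=(\rho_*p^*G)(k-1)$. This object of
$D(\cP_{\le k})$ extends $\Upsilon_{k-1}(G)$.

We first compute its weights at $H_k$. By Lemma~\ref{incidence}, the fiber
product $\Gamma$ of $X$ and $S_k$ is smooth, with excess bundle
$R=\rho^*N_{S_k}/N_{\Gamma/X}$ of rank $k-1$. By derived base change,
$j_k^*\rho_*p^*G$ has a filtration whose quotients are the direct images from
$\Gamma$ of $p^*G\otimes\bigwedge^iR^\vee[i]$. Over the center, $R$ has weight
$2$. Therefore
\[
 \wt_k\Phi(G)\subset[1-k,k-1].
\]
By induction, $\Upsilon_{k-1}(G)$ also extends to an object of
$\cB[1-k,k-1]$. By Theorem~\ref{windows}(b), the two extensions agree on
$\cP_{\le k}$. Thus $\Phi(G)$ is the restriction of an object of
$\cB[1-k,k-1]$.

Let $\mathcal I\subset D(\cP_{\le k})$ be the image of $\cB[-k,k]$. It is thick
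by \eqref{ff}, and it contains $\Phi(G)(\pm1)$ and $\Phi(G)\otimes K(V)$ for all
$G$ and $V$. By the projection formula and Lemma~\ref{incidence},
$\Phi(G)\otimes K(V)$ has a filtration with quotients
\[
 \Phi\bigl(G\otimes(V'^{[k-1]})^\vee\bigr)(-1)[1],\quad
 \Upsilon_k\bigl(q_*(p^*G\otimes r^*V\otimes\cL)\bigr),\quad
 \Phi\bigl(G\otimes V^{[k-1]}\bigr)(1).
\]
The outer terms lie in $\mathcal I$, so the middle term does too. By
Lemma~\ref{hecke}, $\mathcal I$ contains the whole image of $\Upsilon_k$.
\end{proof}

\section{Four Mega-blocks}\label{MegaSection}

The goal of this section is the following theorem, which is the combination of
Propositions~\ref{blocks}, \ref{orthogonal} and~\ref{full}.

\begin{theorem}\label{FamilyTheorem}
For the family of Notation~\ref{family}, the decomposition \eqref{four} holds.
For $k\le g-1$ we have $\cT_k=\langle\cA_0,\ldots,\cA_k\rangle$, where $\cA_l$
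is admissible in $D(\cN)$ and $B$-linearly equivalent to $D(H_l)$.
\end{theorem}

By Lemma~\ref{push}, $\zeta^*$ is fully faithful, and we omit it from the
notation. Every object of $D(\cM)$ extends to $\cP$. So, by
Corollary~\ref{vanishing}, morphism complexes in $D(\cN)$ are perfect over $B$.
Since $H_l$ is smooth and is projective over $B$, every $B$-linear exact functor
from $D(H_l)$, or from its opposite, to $D(B)$ is representable
\cite[Theorem~1.1.3]{BNP}. Therefore every $B$-linear embedding
$D(H_l)\to D(\cN)$ has both adjoints.

\begin{proposition}\label{blocks}
For $0\le k\le g-1$, we have $\cT_k=\langle\cT_{k-1},\cA_k\rangle$ with
$\cA_k\simeq D(H_k)$.
\end{proposition}

\begin{proof}
By induction $\cT_{k-1}$ is admissible, so
$\cT_k=\langle\cT_{k-1},\cA_k\rangle$ for some $\cA_k$. Using \eqref{ff}, view
$\cB=\cB[-k,k]$ as a subcategory of $D(\cM)$. We claim that
\begin{equation}\label{secondSOD}
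 \cB=\bigl\langle\cT_0(-k),\ \ldots,\ \cT_{k-1}(-1),\ \cT_k,\
 \cT_{k-1}(1),\ \ldots,\ \cT_0(k)\bigr\rangle .
\end{equation}
These categories generate $\cB$ by definition. Let $\cT_n(t)$ and
$\cT_{n'}(t')$ be two of them, with $t<t'$. By Lemma~\ref{push}, morphisms from
the second to the first are computed by the cohomology of objects of
$\Theta^{-1}\otimes\cT_m$, where $m=(n-t)+(n'+t')-\epsilon<2k$. This cohomology
vanishes by Proposition~\ref{orthogonal} below, whose proof is independent of
the present one.

Let $\cB'\subset\cB$ be generated by $\cB[-k,k-1]$ and $\cB[1-k,k]$. By
Corollary~\ref{bandSOD}, it is generated by all components of \eqref{firstSOD}
except $\cD_k$. By the definition of a band, it is also generated by the
components of \eqref{secondSOD} with $\cT_k$ replaced by $\cT_{k-1}$. A
component of a semiorthogonal decomposition is equivalent to the quotient by
all the other components. Hence
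\[
 \cA_k\simeq\cB/\cB'\simeq\cD_k\simeq D(H_k).\qedhere
\]
\end{proof}

\begin{proposition}\label{orthogonal}
Let $A\in\cT_m$. Then $R\Gamma(\cN,\Theta^{-j}\otimes A)=0$ if $j=1$ and
$m\le2g-2$, or if $j\in\{2,3\}$ and $m\le2g-3$. Consequently, the four
mega-blocks in \eqref{four} are semiorthogonal.
\end{proposition}

\begin{proof}
We may assume that $A$ is a product of at most $m$ complexes $\cE_V$, so that
it is defined on $\cP$. By Corollary~\ref{vanishing}, a complex on $\cP$ has no
cohomology on $\cM$ if its weights $w$ at $H_l$ satisfy
\[
 w>u_l-d\quad\text{when }u_l\ge0,\qquad
 w<2u_l+2g-2\quad\text{when }u_l\ge1.
\]
For $j=1,2$ we apply this to $\Theta^{-j}\otimes A$, whose weights lie in
$[ju_l-m,ju_l+m]$. For $j=3$, Lemma~\ref{push} allows us to use
$\Theta^{-2}\otimes A(-\epsilon)$ instead. Its weights lie in
$[2u_l-d+1,\,2u_l+2g-3-\epsilon]$. The inequalities hold in all three cases.
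\end{proof}

\begin{proposition}\label{full}
The four mega-blocks in \eqref{four} generate $\bW$.
\end{proposition}

\begin{proof}
At a strictly polystable point, $\Theta$ has weight $0$ and $\cE_V$ has weights
$\pm1$. So the mega-blocks lie in $\bW$.

Put $\alpha=g-d=2-g-\epsilon$. Let $\cG\subset D(\cP)$ be generated by three
twisted bands,
\begin{equation}\label{three}
 \cB[\alpha,g-1],\qquad \Theta^{-1}\otimes\cB[\alpha,g-1],\qquad
 \Theta^{-2}\otimes\cB[\alpha,g-2].
\end{equation}
By \eqref{weights}, their weights at $H_l$ lie in
\[
 I_l=[\alpha,\ g-2+2u_l]\quad(l<d/2),\qquad
 I_g=[-g,\ g-1]\quad(\text{if }d=2g).
\]

We check the hypothesis of Lemma~\ref{generation}. Let $l<d/2$. By
Theorem~\ref{windows}(c), the restriction of $\Theta^{-1}$ to $S_l$ is the
pullback of a line bundle on $H_l$, twisted by $\cO(u_l)$. So, by
Theorem~\ref{BasicBand}, the categories \eqref{three} contain extensions of all
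complexes $\Upsilon_l(G)(t)$ for which $t+l$ lies in
\[
 [\alpha+2l,\ g-1],\qquad [g,\ g-1+u_l],\qquad [g+u_l,\ g-2+2u_l],
\]
respectively. These ranges are consecutive, and they cover all $t$ with
$[t-l,t+l]\subset I_l$. If $d=2g$, there is no such $t$ for $l=g$. Thus $\cG$
consists of all complexes with $\wt_l\subset I_l$ for every $l$.

Let $A\in\bW$. If $d=2g$, then the center $H_g$ lies in $\cM$, and
$\wt_g\zeta^*A\subset I_g$ by the definition of $\bW$. For $l<d/2$, the interval
$I_l$ contains $2a_l+\epsilon-1\ge2a_l$ integers. Using
Theorem~\ref{windows}(b), extend $\zeta^*A$ across $U_{g-1},\ldots,U_0$ in turn,
with weights in these intervals. The extension belongs to $\cG$. Hence
$A=\zeta_*\zeta^*A$ lies in the subcategory generated by the direct images of
the categories \eqref{three}, restricted to $\cM$.

Consider a generator of $\cB[\alpha,\beta]$ with $n$ factors and twist $t$. By
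Lemma~\ref{push}, its direct image lies in $\cT_{n+t}\subset\cT_\beta$ if
$t\ge0$, and in
$\Theta^{-1}\otimes\cT_{n-t-\epsilon}\subset\Theta^{-1}\otimes\cT_{g-2}$ if
$t<0$. So the direct image of each generator of \eqref{three} lies in one of
the four mega-blocks.
\end{proof}

\section{The Special Fiber}\label{FiberSection}

It remains to return to the curve $C$. We now write $\cN_B$, $\cT_{k,B}$,
$\bW_B$ for the objects attached to the family, and $i:\cN\to\cN_B$ for the
inclusion of the fiber.

\begin{proof}[Proof of Theorem~\ref{Main}]
Apply the functor $-\otimes_{D(B)}D(\mathrm{pt})$ to
Theorem~\ref{FamilyTheorem}. It preserves adjoint functors and semiorthogonal
decompositions \cite[Section~3]{Pe}. The stack $\cN_B$ is a quotient of a
quasi-projective scheme by a general linear group, and both $\cN_B$ and $H_k$
are flat over $B$. By \cite[Theorem~1.2]{BFN}, our functor therefore takes
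$D(\cN_B)$ to $\Perf(\cN)$ and $D(H_k)$ to $\Perf(C^{[k]})$. It takes
$\cT_{k,B}$ to $\cT_k$, because restrictions of line bundles on $\cC$ generate
$\Perf(C)$.

We obtain the required decomposition of the admissible subcategory
$\bW'\subset\Perf(\cN)$ generated by $i^*\bW_B$. Clearly $\bW'\subset\bW$. To
prove equality, it suffices to show that an object $A\in\bW$ with
$\RHom(\bW',A)=0$ is zero. The complex $i^*i_*A$ has a finite filtration by
shifts of $A$, so $i_*A\in\bW_B$. Hence
$\RHom(i_*A,i_*A)=\RHom(i^*i_*A,A)=0$, and $A=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{parity}]
The summands of $\cT_k$ and $\cT_{k-1}$ on which $-1$ acts by $(-1)^{k-1}$ have
the same generators. So $-1$ acts on $\cA_k$ by $(-1)^k$. It acts on $\Theta$ by
$(-1)^{\chi(E)}=(-1)^d$. This gives (a).

Let $d$ be odd. A stable sheaf has only scalar endomorphisms. So an isomorphism
$E\simeq E^D$ is unique up to a scalar, and it is symmetric or skew, with a
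sign that is locally constant in families. Thus $\cN$ is a $\mu_2$-gerbe over
an open and closed subscheme of the fixed scheme of $E\mapsto E^D$ in the
projective moduli space of stable sheaves. By Corollary~\ref{flat}, this
subscheme is $N$. Hence $\bW^+=\Perf(N)$, and Theorem~\ref{Main} gives the
assertion for perfect complexes.

Passing to ind-completions gives a decomposition of the category of
quasi-coherent complexes on $N$. On a projective scheme, such a complex $A$ is
bounded and coherent if and only if $\RHom(P,A)$ has finite total dimension for
every perfect complex $P$ \cite[Theorem~1.1.3]{BNP}. So the ind-extension of a
functor between perfect complexes preserves $D^b$ as soon as the functor has a
left adjoint. This applies to the embeddings of the blocks and to their right
adjoints. The projections onto the blocks are built from these functors by
compositions and cones. Therefore the decomposition restricts to $D^b(N)$, with
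blocks $D^b(C^{[k]})$.
\end{proof}

\begin{remark}
Let $C$ be smooth and $d$ odd. By the results on tensor products in
\cite[Section~7]{Te}, after a common twist each of our mega-blocks in $D^b(N)$
is contained in the corresponding mega-block of \cite[Theorem~1.1]{Te}. Since
our decomposition is full, the mega-blocks coincide.
\end{remark}

\end{document}
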